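\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tper}{tper}

\title{Linear Programs Are Exponentially More Expressive\\ than Mean-Payoff Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every mean-payoff game can be simulated by a linear program of linear size, and in fixed dimension the two classes have the same number of order types at first order. We prove that the reverse simulation has exponential cost, even with auxiliary vertices, random moves and arbitrary real rewards.

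First, we compare the Boolean functions that the two classes express when constraints are switched on or rewards are raised. The linear program for bipartite matching on $n+n$ vertices requires games of size $2^{\Omega(\sqrt n/\log n)}$. For every $\varepsilon>0$, explicit programs with $d$ variables and polynomially many constraints require size $2^{d^{1-\varepsilon}}$, whereas $2^{\Oh(d\log d)}$ always suffices.

Second, we show that some real order types can be simulated only by tropical order types with exponentially many points, and that every tropical polyhedral or Metzler spectrahedral lift of the tropical Birkhoff cone has exponential size.

These results follow from one lower bound for cyclic systems of monotone real equations, which we prove by solving the system in a lattice of approximators.
\end{abstract}

\section{Introduction}

\subsection{Motivation: expressivity of linear programs and games}

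Mean-payoff games are equivalent to tropical linear programs~\cite{AGG12}, and replacing a reward $r$ by a coefficient $t^r$, with $t$ large, turns a game into an ordinary linear program~\cite{Sch09,ABGJ14}. How much of linear programming does this special case capture?

Allamigeon, Chen, Gaubert and Goaoc~\cite{ACGG26} approached the question by counting. They proved that, for fixed $d$, there are $n^{d^2n+o(n)}$ labeled tropical order types of $n$ points in dimension $d$. This matches the count over the reals, while parity games give only $n^{dn+o(n)}$. Running time does not tell the two problems apart either: OpenAI recently gave strongly polynomial algorithms for both, based on a common search procedure (see~\cite{Com26}).

\medskip

We measure instead the cost of \emph{simulating} a program by a game. A linear program determines which subsets of its constraints are infeasible. We ask for the smallest game that reproduces this information, when switching on a constraint raises some of the rewards. The game may use any gadgets and any real numbers, and it need not be efficiently constructible. We show that, in the worst case, little can be saved over listing all the minimal infeasible subsystems.

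\subsection{Contributions}

Logarithms are in base $2$ unless another base is shown, $[n]=\{1,\ldots,n\}$, and $\T=\R\cup\{-\infty\}$. An \emph{input} is a subset $z$ of a finite set $E$, identified with its vector of bits $(z_e)_{e\in E}$.

\paragraph{Linear programs and games.}

Consider a finite system of linear inequalities, each of which is either permanent or labeled by an element of $E$. This linear program \emph{expresses} the Boolean function that equals $1$ at $z$ when the permanent inequalities, together with those whose label is in $z$, have no common solution. Its \emph{size} is the number of inequalities.

A \emph{game} is a finite directed graph with an initial vertex, in which every vertex has an outgoing arc and belongs to Max, to Min, or to Nature. The owner of the current vertex chooses the next arc, Nature using a fixed distribution. The game is \emph{deterministic} if Nature owns no vertex. The reward of each arc is a nondecreasing, possibly constant, real function of one input bit, and Max receives the expected $\liminf$ of the average rewards. The game \emph{expresses} the Boolean function that equals $1$ at $z$ when the value of the initial vertex is nonnegative. Its \emph{size} is the number of arcs. In both models a bit may be used any number of times.

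A function expressed by a deterministic game of size $m$ is expressed by a linear program of size $\Oh(m)$; we recall why in Section~\ref{sec:upper}. The converse fails by an exponential margin.

\begin{theorem}\label{thm:games}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The existence of a perfect matching in a subgraph of $K_{n,n}$ is expressed by a linear program of size $(n+1)^2$. Every game expressing it has size $2^{\Omega(\sqrt n/\log n)}$.
\item Fix $D\ge2$. For every multiple $d$ of $D$ there is an explicit linear program with $d$ variables and size $\Oh(d^D)$ whose function requires games of size $2^{\Omega(d^{1-1/D}/\log d)}$.
\item The function of any linear program with $d$ variables and size $d^{\Oh(1)}$ is expressed by a deterministic game of size $2^{\Oh(d\log d)}$.
\end{enumerate}
\end{theorem}

\noindent
Since $D$ is arbitrary, (ii) and (iii) show that the worst-case cost of simulation is $2^{d^{1-o(1)}}$, as the degree of the polynomial bound on the size grows.

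\paragraph{Real and tropical order types.}

The \emph{hull function} of a point sequence $\bm p=(p^0,\ldots,p^N)$ in general position sends $z\subseteq[N]$ to $1$ when $p^0\in\conv\{p^i:i\in z\}$. It depends only on the labeled order type. A signed tropical sequence $\bm q=(q^0,\ldots,q^m)$ in min-general position, in the sense of~\cite{ACGG26}, also has a hull function (see Section~\ref{sec:ordertypes}). We say that $\bm q$ \emph{simulates} $\bm p$ if each of $q^1,\ldots,q^m$ can be declared permanent or given a label in $[N]$ so that, for every $z$, the hull function of $\bm p$ at $z$ equals that of $\bm q$ at the set of points that are permanent or labeled in $z$.

\begin{theorem}\label{thm:ordertypes}
Fix $D\ge2$. For every multiple $d$ of $D$ there is a sequence of $\Oh(d^D)$ points in general position in $\R^d$ such that every signed tropical sequence simulating it, in any dimension, has $2^{\Omega(d^{1-1/D}/\log d)}$ points.
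\end{theorem}

\paragraph{Tropical lifts.}

A \emph{tropical affine form} is a map $y\mapsto\max(c,c_1+y_1,\ldots,c_s+y_s)$ with coefficients in $\T$. It is \emph{linear} if $c=-\infty$. A set has a \emph{tropical lift of size $s$} if it is a coordinate projection of a subset of $\T^s$ defined by at most $s$ inequalities
\begin{equation}\label{eq:metzler}
\ell(y)\le\tfrac12\bigl(\ell'(y)+\ell''(y)\bigr),
\end{equation}
where $\ell,\ell',\ell''$ are tropical affine forms. Taking $\ell'=\ell''$ gives tropical polyhedra, and the general form includes the tropical Metzler spectrahedra of~\cite{AGS19}.

For a permutation $\sigma$ of $[n]$, let $P_\sigma$ have entries $0$ at the positions $(i,\sigma(i))$ and $-\infty$ elsewhere. The \emph{tropical Birkhoff cone} $\mathcal B_n$ consists of the entrywise maxima $\max_\sigma(c_\sigma+P_\sigma)$ with $c_\sigma\in\T$. By Birkhoff's theorem, it is the tropicalization of the cone of nonnegative matrices whose row and column sums are all equal. That cone has at most $n^2$ facets.

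\begin{theorem}\label{thm:lifts}
Every tropical lift of $\mathcal B_n$ has size $2^{\Omega(\sqrt n/\log n)}$.
\end{theorem}

\noindent
Allamigeon, Gaubert and Skomra~\cite{AGS19} proved that the tropicalization of every convex semialgebraic set has a tropical lift. Theorem~\ref{thm:lifts} shows that these lifts cannot have polynomial size, even for polyhedra.

\paragraph{Monotone systems.}

A \emph{monotone system} of size $s$ and arity $k$, over a compact interval $I\supseteq[0,1]$, is a list of equations
\begin{equation}\label{eq:system}
x_i=\varphi_i(u_{i1},\ldots,u_{ik}),\qquad i\in[s],
\end{equation}
in unknowns $x_1,\ldots,x_s\in I$. Each $\varphi_i\colon I^k\to I$ is nondecreasing in every argument, and each $u_{ij}$ is an unknown or an input bit. The dependencies may be cyclic and the $\varphi_i$ may be discontinuous. The system \emph{accepts} $z$ if $x_1=1$ in every solution, and \emph{rejects} $z$ if $x_1=0$ in every solution. It \emph{computes} $f$ if it accepts $f^{-1}(1)$ and rejects $f^{-1}(0)$.

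Our hard inputs are hypergraphs. Let $V=[D]\times[n]$, and let $E$ be the set of the $n^D$ \emph{edges}, that is, the subsets of $V$ with one vertex in each part $\{c\}\times[n]$. A \emph{matching} is a set of pairwise disjoint edges, and it is \emph{perfect} if it has $n$ edges. For $W\subseteq V$, put
\[H_W=\{e\in E:e\cap W\ne\varnothing\}.\]

\begin{theorem}\label{thm:systems}
Let $n,D,k\ge2$ and $0<\tau<n$. A monotone system of arity $k$ that accepts every perfect matching, and rejects $H_W$ whenever $|W|\le\tau$, has size at least $2^{Dh}$, where
\[h=\left\lfloor\frac{\tau}{2^{11}\,kD\,n^{1/D}\log n}\right\rfloor.\]
\end{theorem}

\noindent
The condition on \emph{every} solution is essential. If only the least solution is consulted, every monotone function has a system of linear size (Appendix~\ref{app:least}).

\subsection{Context and related work}

\paragraph{Monotone circuits.}

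An acyclic monotone system of arity $2$ is a monotone real circuit. Razborov's approximation method~\cite{Raz85}, developed further by Alon and Boppana~\cite{AB87}, gives lower bounds for monotone Boolean circuits, and Pudl\'ak~\cite{Pud97} and Haken and Cook~\cite{HC99} obtained such bounds for real circuits. For bipartite matching, Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{CGRSS25} proved the Boolean bound $2^{n^{1/3-o(1)}}$. It has since been raised to $2^{\Omega(\sqrt n)}$, as quoted in~\cite{Kar26}. We have not seen the proof of the latter bound, which may overlap with Section~\ref{sec:cover}, and we claim no improvement for Boolean circuits on bipartite matching.

These results do not apply directly to games. Unrolling the equations of a game takes a number of steps that depends on the rewards and can be exponential in the number of arcs, and the usual method incurs an error at every step. Loops in Boolean circuits were related to the approximation method in~\cite{NM95}, but there the iteration stabilizes after linearly many steps.

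\paragraph{Linear programs and tropical circuits.}

Linear programs were studied as a model for monotone Boolean functions by de Oliveira Oliveira and Pudl\'ak~\cite{OP19}, who separated them from monotone Boolean circuits. On the tropical side, Jerrum and Snir~\cite{JS82} proved an exponential lower bound for $(\max,+)$ circuits computing the tropical permanent, and Hertrich and Stargalla~\cite{HS26} allow multiplication by positive scalars as well. Those circuits are acyclic and compute convex functions, whereas games have both cycles and a minimizing player. We know of no earlier superpolynomial separation between linear programs and mean-payoff games.

\paragraph{Techniques.}

We use a closure operator defined by a probability threshold, as in~\cite{CKR22}. Our combinatorial estimate combines the minimal fragments of Park and Pham~\cite{PP24} with the idea, from~\cite{CGRSS25}, of giving each edge of a matching its own block of vertices. The new step is to treat the whole system at once. Closure preserves the order of real-valued approximators, so the approximated equations have a solution. We then pay for errors once per equation, at that solution.

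\paragraph{Scope.}

Our bounds concern monotone simulations and do not restrict general polynomial-time reductions. They also require the dimension to grow. We leave open whether, in the fixed-dimensional regime of~\cite{ACGG26}, a program of size $N$ in dimension $d$ can be simulated in size $C(d)N^{\Oh(1)}$.

\section{The upper bounds of Theorem~\ref{thm:games}}\label{sec:upper}

We describe the hard programs and recall the simulations in both directions. Everything in this section is standard.

\paragraph{The covering program.}

With $V$ and $E$ as above, consider the following program in $d=Dn$ variables:
\begin{equation}\label{eq:lp}
y_v\ge0\quad(v\in V),\qquad \sum_{v\in V}y_v\le n-1,\qquad \sum_{v\in e}y_v\ge1\quad(e\in E).
\end{equation}
The inequality of an edge $e$ has label $e$, and the others are permanent. If $z$ contains a perfect matching, summing its inequalities shows that the program is infeasible. If $z\subseteq H_W$ with $|W|\le n-1$, the indicator vector of $W$ is a solution. For $D=2$, K\H{o}nig's theorem says that one of these two cases always occurs. This gives the first assertion of Theorem~\ref{thm:games}~(i).

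\paragraph{From programs to games.}

By Helly's theorem, an infeasible system in $d$ variables has an infeasible subsystem of at most $d+1$ inequalities. Given a program of size $N$, let Max choose such a subsystem and let Min choose one of its inequalities. The play then enters a loop whose reward is $1$ if that inequality is permanent and $2z_e-1$ if it has label $e$. Max may also concede, by entering a loop of reward $-1$. This game expresses the same function and has size $\Oh(dN^{d+1})$, which proves Theorem~\ref{thm:games}~(iii).

\paragraph{From deterministic games to programs.}

Consider a deterministic game with $m$ arcs and initial vertex $u_0$. Let $F_z(y)_u$ be the maximum or the minimum, according to the owner of $u$, of $r_a(z)+y_v$ over the arcs $a=(u,v)$. The value of $u_0$ is nonnegative if and only if $y\le F_z(y)$ has a solution over $\T$ with $y_{u_0}=0$~\cite{AGG12}.

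Write $r_a^0\le r_a^1$ for the two possible rewards of $a=(u,v)$. For $t>1$, introduce nonnegative variables subject to
\[
Y_{u_0}=1,\qquad Y_a\le t^{r_a^0}Y_v+Y'_a,\qquad Y'_a\le t^{r_a^1}Y_v,
\]
and to $Y_u\le\sum_{a=(u,v)}Y_a$ at the vertices of Max and $Y_u\le Y_a$ for all $a=(u,v)$ at those of Min. Delete the variable $Y'_a$ when the bit read by $a$ is $0$. A tropical solution $y$ gives a real one with $Y_u=t^{y_u}$. Conversely, a real solution gives $y\le F_z(y)+\log_t(2m)$ for $y_u=\log_tY_u$, so the value is at least $-\log_t(2m)$. There are finitely many inputs, so for large $t$ the real system is feasible exactly when the value is nonnegative. Its Farkas alternative, in which each $Y'_a$ becomes a labeled inequality, is a program of size $\Oh(m)$ expressing the same function.

\section{The lower bound of Theorem~\ref{thm:systems}}\label{sec:systems}

The proof has three steps. We first define approximators and a closure operator that rarely changes their value on a random input $H_W$. We then show that the value of a closed approximator on a random perfect matching is usually attained on very few edges. Finally, we solve~\eqref{eq:system} over the approximators and compare the result with the true solutions.

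\subsection{Preparation: parameters and random inputs}

The theorem is trivial if $h=0$, so assume $h\ge1$. Put
\[
w=kh,\qquad p=128\,n^{1/D-1},\qquad \kappa=\Bigl(\frac{32}{p}\Bigr)^{D}=\frac{n^{D-1}}{4^D},\qquad
K=\lceil6w\log n\rceil,\qquad \varepsilon=n^{-2Dw}.
\]
From $h\ge1$ we get $n>2^{12}n^{1/D}$, so $1/n\le p<1$ and $\kappa>1$. Since $K\le7w\log n$, the definition of $h$ also gives
\begin{equation}\label{eq:budget}
w\le\tau/16,\qquad KpDn\le896\,wDn^{1/D}\log n\le7\tau/16.
\end{equation}

A \emph{layer} is a random subset of $V$ containing each vertex independently with probability $p$. Throughout this section, $W$ is the union of $K$ independent layers and $H=H_W$. We also let $G$ be a uniformly random perfect matching. As $w\le n/2$, a fixed matching $\alpha$ with at most $w$ edges satisfies
\begin{equation}\label{eq:spread}
\Pr[\alpha\subseteq G]=\prod_{i=0}^{|\alpha|-1}(n-i)^{-(D-1)}\le(2/n)^{(D-1)|\alpha|}\le(2^D\kappa)^{-|\alpha|}.
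\end{equation}

We use the Knaster--Tarski theorem~\cite{Tar55} in the following form. An order-preserving self-map $F$ of a complete lattice has a fixed point. More precisely, it has one below every $x$ with $F(x)\le x$, and one above every $x$ with $x\le F(x)$.

\subsection{Approximators and their closure}

Let $\M$ be the set of matchings with at most $w$ edges, including the empty one, so that $|\M|\le2n^{Dw}$. An \emph{approximator} is a map $A\colon\M\to I$ that is nondecreasing for inclusion. Approximators form a complete lattice under the pointwise order. The value of $A$ on an input $z\subseteq E$ is
\[A[z]=\max\{A(\alpha):\alpha\in\M,\ \alpha\subseteq z\}.\]
We call $A$ \emph{closed} if
\begin{equation}\label{eq:closed}
\Pr\bigl[A[\beta\cup H]\le A(\beta)\bigr]>\varepsilon\qquad\text{for every }\beta\in\M.
\end{equation}

\begin{lemma}[Closure]\label{lem:closure}
For every approximator $C$ there is a least closed approximator $\overline C\ge C$. The map $C\mapsto\overline C$ preserves the order, and
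\[\Pr\bigl[\overline C[H]>C[H]\bigr]\le2n^{-Dw}.\]
\end{lemma}

\begin{proof}
Start from $A=C$ and repeat the following step while~\eqref{eq:closed} fails at some $\beta$. Since $\varepsilon<1$, the map $A$ takes a value larger than $A(\beta)$. Let $\theta$ be the smallest such value. The event
\[\mathcal E=\bigl\{A[\beta\cup H]<\theta\bigr\},\]
which we call the event of this step, has probability at most $\varepsilon$. The step replaces $A(\alpha)$ by $\max(A(\alpha),\theta)$ for all $\alpha\supseteq\beta$. Values only increase and remain in the finite range of $C$, so the process stops at a closed approximator $\overline C$.

Let $B$ be closed, and suppose that $B\ge A$ before a step. If $B(\beta)<\theta$, then the event $B[\beta\cup H]\le B(\beta)$ is contained in $\mathcal E$, contradicting~\eqref{eq:closed} for $B$. Thus $B\ge A$ after the step too. This shows that $\overline C$ is the least closed approximator above $C$, and it follows that closure preserves the order.

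Finally, fix an outcome $H$ with $\theta\coloneqq\overline C[H]>C[H]$, and consider the step at which $A[H]$ reaches $\theta$. This step raises some $\beta\subseteq H$ to $\theta$. Just before it, $A[\beta\cup H]=A[H]<\theta$, so its event occurs. It is also the last step performed at $\beta$, since $\overline C(\beta)\le\overline C[H]=\theta$. The sequence of steps does not depend on $H$, and each $\beta$ has at most one last step. The probability in the statement is therefore at most $|\M|\varepsilon\le2n^{-Dw}$.
\end{proof}

\subsection{Closed approximators have few essential matchings}\label{sec:cover}

The \emph{weight} of a family $\U\subseteq\M$ is $\sum_{\beta\in\U}\kappa^{-|\beta|}$.

\begin{proposition}\label{prop:cover}
Let $\F\subseteq\M$, and suppose that with probability greater than $\varepsilon$ no member of $\F$ is contained in $H$. Then there is a family $\U\subseteq\M\setminus\{\varnothing\}$ of weight at most $1/2$ such that every member of $\F$ contains a member of $\U$.
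\end{proposition}

We first draw the consequence that we need. A nonempty $\alpha\in\M$ is \emph{essential} for $A$ if $A(\beta)<A(\alpha)$ for all $\beta\subsetneq\alpha$.

\begin{corollary}\label{cor:essential}
If $A$ is closed, then with probability at least $1-2^{-Dh}$ there is a matching $\alpha\subseteq G$ with $|\alpha|\le h$ and $A(\alpha)=A[G]$.
\end{corollary}

\begin{proof}
For $\beta\in\M$, let
\[\F_\beta=\{\alpha\setminus\beta:\ \alpha\in\M,\ \alpha\supseteq\beta,\ A(\alpha)>A(\beta)\}.\]
If $H$ contains a member of $\F_\beta$, then $A[\beta\cup H]>A(\beta)$. By~\eqref{eq:closed}, Proposition~\ref{prop:cover} applies to $\F_\beta$ and gives a family $\U_\beta$.

If $\alpha$ is essential and $\beta\subsetneq\alpha$, then $\alpha\setminus\beta\in\F_\beta$, so $\alpha\setminus\beta$ contains a member of $\U_\beta$. Hence there is a chain $\varnothing=\beta_0\subsetneq\cdots\subsetneq\beta_r=\alpha$ with $\beta_{i+1}\setminus\beta_i\in\U_{\beta_i}$ for all $i$. Over all such chains of length $r$, the sum of $\kappa^{-|\beta_r|}$ is at most $2^{-r}$. The essential matchings thus have total weight at most $1$.

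By~\eqref{eq:spread}, the probability that $G$ contains an essential matching with more than $h$ edges is at most $2^{-Dh}$. To conclude, note that an inclusion-minimal $\alpha\subseteq G$ attaining $A[G]$ is either empty or essential.
\end{proof}

\subsubsection{Intuition for the proof of Proposition~\ref{prop:cover}}

We expose the layers gradually and keep track of the parts of the matchings that have not yet been hit. When these parts have at most $j$ edges, $j$ further layers usually reduce them to a family of about $p^{-Dj}$ parts. Those that still have almost $j$ edges have small total weight and go into $\U$. We continue with the others. If the empty part ever appears, then $H$ contains a member of $\F$.

\subsubsection{Proof of Proposition~\ref{prop:cover}}

One round is described by the next lemma. The counting in part (iii) is the argument of Park and Pham~\cite{PP24}.

\begin{lemma}\label{lem:round}
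Let $\F$ be a family of matchings with at most $j$ edges each, and let $W_1,\ldots,W_j$ be independent layers. There is a family $\F'$, determined by $\F$ and these layers, such that:
\begin{enumerate}[label=(\roman*)]
\item every member of $\F$ contains a member of $\F'$;
\item every $\beta\in\F'$ is contained in some $\alpha'\in\F$ such that each edge of $\alpha'\setminus\beta$ meets $W_1\cup\cdots\cup W_j$;
\item $\Ex|\F'|\le(2/p)^{Dj}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a numbering $e_1,e_2,\ldots$ of the edges of each $\alpha\in\F$, and put
\[\widehat\alpha=\bigcup_i\,\{i\}\times e_i,\qquad X=\bigcup_{i\in[j]}\{i\}\times W_i.\]
Then $|\widehat\alpha|\le Dj$, and $X$ contains each element of $[j]\times V$ independently with probability $p$.

For $\alpha\in\F$, choose $\alpha'\in\F$ with $\widehat{\alpha'}\subseteq\widehat\alpha\cup X$ so that $T_\alpha=\widehat{\alpha'}\setminus X$ has minimum size. For $T\subseteq[j]\times V$, let $\beta(T)$ be the set of edges $e$ such that $\{i\}\times e\subseteq T$ for some $i$. Define $\F'=\{\beta(T_\alpha):\alpha\in\F\}$.

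Since $T_\alpha\subseteq\widehat\alpha\cap\widehat{\alpha'}$, we have $\beta(T_\alpha)\subseteq\alpha\cap\alpha'$. If the $i$th edge of $\alpha'$ is not in $\beta(T_\alpha)$, then it meets $W_i$. This proves (i) and (ii).

For (iii), we bound the expected number of distinct sets $T_\alpha$. For each $Z\subseteq[j]\times V$ that contains some $\widehat\alpha$, fix one $\alpha_Z\in\F$ with $\widehat{\alpha_Z}\subseteq Z$. Consider a pair $(X,T)$ with $T=T_\alpha$ for some $\alpha$, and let $Z=X\cup T$. Then $Z\supseteq\widehat{\alpha'}$, so $\alpha_Z$ is defined. Moreover $\widehat{\alpha_Z}\subseteq\widehat\alpha\cup X$ and $\widehat{\alpha_Z}\setminus X\subseteq T$. By minimality the last inclusion is an equality, so $T\subseteq\widehat{\alpha_Z}$. As $X=Z\setminus T$, each $Z$ comes from at most $2^{Dj}$ pairs. The outcome $X$ is at most $p^{-|T|}\le p^{-Dj}$ times as likely as the outcome $Z$. Summing over $Z$ gives (iii).
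\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Let $\gamma=1/\log n$, $j_0=w$ and $j_{i+1}=\lfloor(1-\gamma)j_i\rfloor$. This sequence decreases strictly until it reaches $j_m=0$, and $\sum_ij_i\le w\log n$. Extend the $K$ layers of $W$ to an infinite independent sequence, to be used in order.

Start with $\F_0=\F$ and $\U=\varnothing$. At stage $i<m$, the members of $\F_i$ have at most $j_i$ edges. Apply Lemma~\ref{lem:round} to $\F_i$ with $j_i$ fresh layers, and repeat the attempt until the resulting family satisfies $|\F'|\le(4/p)^{Dj_i}$. By Markov's inequality, each attempt fails with conditional probability at most $2^{-Dj_i}$. Add to $\U$ the members of $\F'$ with more than $j_{i+1}$ edges, and let $\F_{i+1}$ consist of the others.

The members added to $\U$ have more than $(1-\gamma)j_i$ edges, and $\kappa^\gamma\le n^{D\gamma}=2^D$. Their weight is therefore at most
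\[(4/p)^{Dj_i}\,\kappa^{-(1-\gamma)j_i}\le(4/p)^{Dj_i}\,(p/32)^{Dj_i}\,2^{Dj_i}=4^{-Dj_i}.\]
The total weight of $\U$ is at most $\sum_{j\ge1}16^{-j}<1/2$.

Let $N_i$ be the number of attempts at stage $i$, and let $\Lambda=\sum_iN_ij_i$ be the number of layers used. With $q=2^{Dj_i/2}\ge2$, and conditionally on the earlier stages,
\[\Ex\bigl[q^{N_i}\bigr]\le\sum_{r\ge1}q^r\,q^{-2(r-1)}\le2q\le q^2.\]
Hence $\Ex[2^{D\Lambda/2}]\le2^{D\sum_ij_i}\le n^{Dw}$, and $\Pr[\Lambda>K]\le n^{Dw}2^{-DK/2}\le\varepsilon$.

By the hypothesis, there is an outcome in which $\Lambda\le K$ and $H$ contains no member of $\F$. In this outcome $\varnothing\notin\F_m$, since otherwise repeated use of (ii) would give a member of $\F$ all of whose edges meet $W$. As $j_m=0$, the family $\F_m$ is empty. Repeated use of (i) now shows that every member of $\F$ contains a member of $\U$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:systems}}

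Suppose that a system~\eqref{eq:system} satisfies the hypotheses of the theorem and has size $s<2^{Dh}$. Write it as $x=F_z(x)$, where $F_z$ is an order-preserving self-map of $I^s$.

\paragraph{Solving the system over the approximators.}

Represent the bit $z_e$ by the approximator that equals $1$ on the matchings containing $e$ and $0$ on the others. Its value on every input $z$ is $z_e$. Given approximators $A_1,\ldots,A_s$ representing the unknowns, let $U_{ij}$ be the approximator representing $u_{ij}$, and put
\[C_i(\alpha)=\varphi_i\bigl(U_{i1}(\alpha),\ldots,U_{ik}(\alpha)\bigr).\]
By Lemma~\ref{lem:closure}, the map $(A_1,\ldots,A_s)\mapsto(\overline{C_1},\ldots,\overline{C_s})$ preserves the order. It therefore has a fixed point, and from now on we assume that
\[A_i=\overline{C_i}\qquad\text{for all }i\in[s].\]
For an input $z$, let $a(z)=(A_1[z],\ldots,A_s[z])$.

\paragraph{An accepted input.}

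By Corollary~\ref{cor:essential} and $s<2^{Dh}$, there is a perfect matching $G$ such that every $A_i[G]$ is attained on at most $h$ edges of $G$. The same holds for the input bits, since $h\ge1$. Fix $i$, and choose such a set of edges for each of $U_{i1},\ldots,U_{ik}$. Their union $\alpha\subseteq G$ has at most $kh=w$ edges, so
\[A_i[G]\ge C_i(\alpha)\ge\varphi_i\bigl(U_{i1}[G],\ldots,U_{ik}[G]\bigr).\]
Thus $a(G)\ge F_G(a(G))$, and the system has a solution below $a(G)$. As $G$ is accepted, $A_1[G]\ge1$. In particular, some matching $\alpha^*$ with at most $h$ edges satisfies $A_1(\alpha^*)\ge1$.

\paragraph{A rejected input.}

Choose one vertex in each edge of $\alpha^*$. The first layer contains all these vertices with probability at least $p^h\ge n^{-h}$. Conditionally on this event, $\alpha^*\subseteq H$, and~\eqref{eq:budget} gives $\Ex|W|\le h+KpDn\le\tau/2$. By Markov's inequality,
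\[\Pr\bigl[\alpha^*\subseteq H\text{ and }|W|\le\tau\bigr]\ge\tfrac12n^{-h}.\]
By Lemma~\ref{lem:closure}, the probability that $A_i[H]>C_i[H]$ for some $i$ is at most
\[2sn^{-Dw}\le2\cdot2^{Dh}n^{-2Dh}<\tfrac12n^{-h}.\]
We can thus fix $W$ with $|W|\le\tau$, $\alpha^*\subseteq H$ and
\[A_i[H]=C_i[H]\le\varphi_i\bigl(U_{i1}[H],\ldots,U_{ik}[H]\bigr)\qquad\text{for all }i\in[s].\]
This says that $a(H)\le F_H(a(H))$, so the system has a solution $x\ge a(H)$. It satisfies $x_1\ge A_1(\alpha^*)\ge1$, although $H$ is rejected. This contradiction proves the theorem. \qed

\section{The lower bounds of Theorem~\ref{thm:games}}

We turn a game into a monotone system by discounting, which makes the solution unique. For $0<\lambda<1$, consider the equations
\begin{equation}\label{eq:discount}
x_a=(1-\lambda)\,r_a(z)+\lambda x_v\quad\text{for each arc }a=(u,v),\qquad
x_u=\operatorname{op}_u\bigl(x_a:a\text{ leaves }u\bigr),
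\end{equation}
where $\operatorname{op}_u$ is the maximum, the minimum or the expectation, according to the owner of $u$. These equations have a unique real solution~\cite{Sha53}, and $x_u$ tends to the mean-payoff value of $u$ as $\lambda\to1$~\cite{LL69}.

\begin{lemma}\label{lem:game}
A function expressed by a game of size $m$ is computed by a monotone system of arity $2$ and size at most $2m+1$.
\end{lemma}

\begin{proof}
Let $u_0$ be the initial vertex. Since there are finitely many inputs, there is $\delta>0$ such that every negative value of $u_0$ is less than $-2\delta$. For the same reason, we can fix $\lambda$ so that $x_{u_0}$ is within $\delta$ of the value on every input.

Take $I=[-R,R]$, where $R\ge1$ bounds the absolute values of the rewards. The operations in~\eqref{eq:discount} are nondecreasing and preserve $I$. At a vertex of out-degree $b$, the operation $\operatorname{op}_u$ can be computed by at most $b$ successive binary maxima, minima or weighted averages. The intermediate unknowns are determined by the others, so the solution remains unique. Add an output unknown equal to $1$ if $x_{u_0}\ge-\delta$ and to $0$ otherwise.
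\end{proof}

\begin{proof}[Proof of the lower bounds of Theorem~\ref{thm:games}]
The function of program~\eqref{eq:lp} equals $1$ on perfect matchings and $0$ on $H_W$ for $|W|\le n-1$. Suppose that a game of size $m$ expresses it. Lemma~\ref{lem:game} and Theorem~\ref{thm:systems}, with $k=2$ and $\tau=n-1$, give
\[\log(2m+1)\ge\frac{n-1}{2^{12}\,n^{1/D}\log n}-D.\]
This is (i) for $D=2$, and (ii) for fixed $D$ and $d=Dn$.
\end{proof}

The argument also tolerates a large gap. Recall that the tropical permanent of $X\in\R^{n\times n}$ is $\tper X=\max_\sigma\sum_iX_{i,\sigma(i)}$.

\begin{corollary}
Fix $\eta\in(0,1/2]$ and put $g=n^{1/2-\eta}$. A game whose value lies between $(\tper X)/g$ and $\tper X$ for every $X\in\{0,1\}^{n\times n}$ has size $2^{\Omega(n^\eta/\log n)}$.
\end{corollary}

\begin{proof}
Subtract $n/g$ from every reward. The value is now nonnegative on perfect matchings, and negative on $H_W$ when $|W|\le n/(2g)$. Apply Lemma~\ref{lem:game} and Theorem~\ref{thm:systems} with $D=k=2$ and $\tau=n/(2g)$.
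\end{proof}

\begin{remark}
The outputs of some monotone systems can serve as input bits of another. The lower bounds therefore also hold for the total size of any circuit whose gates are games, each reading the outcomes of earlier ones.
\end{remark}

\section{Tropical lifts and tropical order types}

We now prove Theorems~\ref{thm:lifts} and~\ref{thm:ordertypes}. Both reduce to a question about the supports of the points of a tropical cone.

\subsection{Supports in tropical cones}

\begin{lemma}\label{lem:cone}
Let $\mathcal C\subseteq\T^{\{0,\ldots,s\}}$ be defined by $\Oh(s)$ inequalities~\eqref{eq:metzler} with linear forms, and let some of the coordinates be labeled by elements of $E$. Put $f(z)=1$ if there is $y\in\mathcal C$ with $y_0>-\infty$ such that $y_j=-\infty$ for every coordinate $j$ with a label outside $z$, and $f(z)=0$ otherwise. Then $f$ is computed by a monotone system of arity $2$ and size $\Oh(s^2)$.
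\end{lemma}

\begin{proof}
Define $F_z(y)_j=-\infty$ if $j$ has a label outside $z$. Otherwise, let $F_z(y)_j$ be the minimum of $\frac12(\ell'(y)+\ell''(y))-c_j$ over the inequalities whose left-hand side $\ell$ has a finite coefficient $c_j$ at $y_j$. An empty minimum is $+\infty$. Then $f(z)=1$ if and only if $y\le F_z(y)$ has a solution with $y_0>-\infty$. The map $F_z$ preserves the order, commutes with adding a constant to all coordinates, and is continuous on $[-\infty,0]^{s+1}$.

For $R\ge1$, consider the equations
\begin{equation}\label{eq:clip}
y_j=\max\bigl(-R,\ \min(0,\ F_z(y)_j+1/R)\bigr),\qquad 0\le j\le s.
\end{equation}

Suppose first that $f(z)=1$, and fix a witness $y^*$, shifted so that $y^*\le0$. We claim that every solution of~\eqref{eq:clip} satisfies $y\ge y^*$. Otherwise, let $\delta=\max_j(y^*_j-y_j)>0$ be attained at $j$. Then
\[F_z(y)_j\ge F_z(y^*)_j-\delta\ge y^*_j-\delta=y_j.\]
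Equation~\eqref{eq:clip} gives $y_j\ge\min(0,y_j+1/R)$, so $y_j=0$. This contradicts $y_j<y^*_j\le0$. Hence $y_0\ge y^*_0$, a finite bound independent of $R$.

Suppose next that $f(z)=0$. We claim that the supremum of $y_0$ over the solutions of~\eqref{eq:clip} tends to $-\infty$ as $R\to\infty$. Otherwise, by compactness, a sequence of solutions with $R\to\infty$ converges in $[-\infty,0]^{s+1}$ to a point $y$ with $y_0>-\infty$. By continuity $y\le F_z(y)$, contradicting $f(z)=0$.

There are finitely many inputs, so for a large fixed $R$ a single threshold on $y_0$ gives $f(z)$ at every solution. The right-hand sides of~\eqref{eq:clip} are computed from $y$ and $z$ by $\Oh(s^2)$ nondecreasing binary operations. Infinite constants are absorbed by the truncation to $[-R,0]$. The remaining intermediate values are bounded, so we may take $I$ to contain them all and truncate every operation to $I$.
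\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifts}]
Take $D=2$, so that $E$ indexes the matrix entries. A graph $z$ has a perfect matching if and only if $\mathcal B_n$ contains a matrix that has a finite entry and equals $-\infty$ outside $z$.

Given a lift of size $s$, replace each constant term $c$ by $c+y_*$, where $y_*$ is a new coordinate. Label the coordinates $y_e$ of the matrix by $e$. Add a coordinate $y_0$ and the inequalities $y_0\le y_*$ and $y_0\le\max_ey_e$. For this cone, the function of Lemma~\ref{lem:cone} is the perfect matching function. Theorem~\ref{thm:systems} gives $s^2\ge2^{\Omega(\sqrt n/\log n)}$.
\end{proof}

\subsection{Hull functions of tropical order types}\label{sec:ordertypes}

We recall the definitions of~\cite{ACGG26}. A nonzero signed tropical number consists of a sign and a real modulus $a$, and its \emph{lift} is $\pm t^a$. The homogenized matrix of a sequence $\bm q=(q^0,\ldots,q^m)$ in dimension $d'$ lifts to the matrix with rows $(q^j(t),1)$. The sequence is in \emph{min-general position} if all entries are nonzero and, in the expansion of each minor of this matrix, the terms of largest exponent have the same sign. Every minor then has a constant nonzero sign for large $t$. The hull function of $\bm q$ is that of $\bm q(t)$ for large $t$.

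Let $M(t)$ be the lifted matrix with row $0$ negated, and write $M_{jc}(t)=\sigma_{jc}t^{a_{jc}}$ with $\sigma_{jc}=\pm1$.

\begin{lemma}\label{lem:hull}
The hull function of $\bm q$ equals $1$ at $S\subseteq[m]$ if and only if there is $y\in\T^{\{0,\ldots,m\}}$, with $y_0>-\infty$ and $y_j=-\infty$ for $j\notin S\cup\{0\}$, such that
\begin{equation}\label{eq:balance}
\max_{j:\,\sigma_{jc}=+1}(a_{jc}+y_j)=\max_{j:\,\sigma_{jc}=-1}(a_{jc}+y_j)\qquad\text{for every column }c.
\end{equation}
\end{lemma}

\begin{proof}
We have $q^0(t)\in\conv\{q^j(t):j\in S\}$ if and only if $\mu^\top M(t)=0$ for some $\mu\ge0$ supported in $S\cup\{0\}$ with $\mu_0=1$. The last column forces $\mu\le1$. If such a vector $\mu(t)$ exists for all large $t$, then any limit point of $\log_t\mu(t)$ in $[-\infty,0]^{m+1}$ satisfies~\eqref{eq:balance}.

Conversely, given $y$, put $\mu_j=t^{y_j}$. In the $c$th coordinate of $\mu^\top M(t)$, the sum of the positive terms and the sum of the negative terms have the same leading exponent. This exponent is finite because $y_0$ and $a_{0c}$ are. We can therefore make that coordinate vanish by multiplying the positive entries of column $c$ by a factor that tends to a positive finite limit. Doing so in every column gives a matrix $M'(t)$ with $\mu^\top M'(t)=0$.

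By min-general position, these factors change the sign of no minor when $t$ is large. The rows of $M(t)$ and of $M'(t)$ thus define the same oriented matroid, and their linear dependencies have the same sign patterns. So $M(t)$ has a nonnegative dependency with the same support as $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordertypes}]
Let $d=Dn$. In $\R^V$, write $\one_S$ for the indicator vector of $S\subseteq V$, and consider the points
\[p^0=\frac{3}{2n}\one_V,\qquad p^e=\one_e\quad(e\in E),\qquad p^v=7D\,\one_{\{v\}}\quad(v\in V).\]
For $z\subseteq E$, let $P(z)$ be the convex hull of all the $p^v$ and of the $p^e$ with $e\in z$.

If $z$ is a perfect matching, then $P(z)$ contains $b=\one_V/n$. The points $b$ and $p^v$ span a full-dimensional simplex. The barycenter of the $p^v$ is $7b$, and $p^0=\frac{11}{12}b+\frac1{12}(7b)$. Hence $p^0$ is interior to $P(z)$.

If $z=H_W$ with $|W|\le n/2$, consider the linear form
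\[x\longmapsto\sum_{v\in W}x_v+\frac1{7D}\sum_{v\in V}x_v.\]
It is at least $1$ on $P(z)$ and at most $\frac34+\frac3{14}<1$ at $p^0$. Both conclusions survive a small perturbation, so we may move the points into general position.

Suppose that $\bm q=(q^0,\ldots,q^m)$, in dimension $d'$, simulates the perturbed sequence. Its hull function is not identically zero, so its lifted points are affinely dependent, and min-general position forces $d'<m$. Thus~\eqref{eq:balance} amounts to at most $2m$ inequalities. Make permanent the points of $\bm q$ whose label is one of the $p^v$. Lemmas~\ref{lem:hull} and~\ref{lem:cone} give a system of arity $2$ and size $\Oh(m^2)$ that satisfies the hypotheses of Theorem~\ref{thm:systems} with $\tau=n/2$. The bound on $m$ follows.
\end{proof}

\appendix

\section{Why all solutions must be consulted}\label{app:least}

Let $f$ be a nonconstant monotone function on the subsets of $[N]$, and let $Z_0,\ldots,Z_{r-1}$ be the maximal sets on which it vanishes. On $I=[0,r]$, define
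\[
\varphi_i(x,b)=
\begin{cases}
\max\bigl(x,\lfloor x\rfloor+\frac12\bigr)&\text{if }b\ge1,\ x<r\text{ and }i\notin Z_{\lfloor x\rfloor},\\
x&\text{otherwise.}
\end{cases}
\]
These maps are nondecreasing and preserve the integer part of $x$. Consider the system
\[x_i=\varphi_i(x_{i-1},z_i)\quad(i\in[N]),\qquad x_0=\lceil x_N\rceil.\]
It has a solution with $x_0=j$ exactly when $j=r$, or $j<r$ and $z\subseteq Z_j$. Its least solution therefore has $x_0=r$ if and only if $f(z)=1$, although it has only $N+1$ equations. So circuit lower bounds do not extend to cyclic real systems read at their least solution. They extend to games because discounting makes the solution unique.

\end{document}
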